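\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumitem,hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\tr}{tr}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\Qbar}{\QQ^{\textup{al}}}
\newcommand{\new}{\textup{new}}
\newcommand{\old}{\textup{old}}
\newcommand{\hF}{h_{\textup{Fal}}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
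\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newenvironment{enumalph}{\begin{enumerate}[label={\normalfont(\alph*)}]}{\end{enumerate}}

\begin{document}
\title[Uniformity for genuine QM surfaces]{On Serre's uniformity question for genuine abelian surfaces with quaternionic multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider abelian surfaces with quaternionic multiplication over an imaginary quadratic field $K$ that are geometrically simple and not geometrically isogenous to their conjugates. We show that their quaternion discriminant, and every prime at which their residual Galois representation fails to be surjective, is bounded by an absolute, effective power of the discriminant of $K$. It follows that their adelic Galois images have bounded index.
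\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K$ be an imaginary quadratic field, and let $F$ be a Bianchi newform over $K$ of weight $2$ with trivial character and rational Hecke eigenvalues. A conjecture of Taylor \cite{Taylor} predicts that $F$ belongs either to an elliptic curve or to an abelian surface with \emph{quaternionic multiplication} (QM) by a division algebra. Cremona, Demb\'el\'e, Pacetti, Schembri, and Voight \cite{CDPSV} found forty forms of the second kind in the LMFDB. Twenty-four are twists of base change. The other sixteen belong to surfaces found by Schembri \cite{Schembri} and have no source over $\QQ$.

The quaternion algebras in these examples all have small discriminant. One would like to know which algebras can occur over $K$, and how small the image of Galois can be. The first question falls under Coleman's conjecture on endomorphism rings \cite{BFGR}. The second is the analogue for QM surfaces of Serre's uniformity question \cite{Serre72}. In this paper we prove uniform bounds for both in the case of surfaces that do not come from $\QQ$.

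Write $\Gal(K\,|\,\QQ)=\langle\tau\rangle$. By a \emph{QM surface} over $K$ we mean an abelian surface $A$ over $K$ such that $\End(A)\otimes\QQ$ contains an indefinite division quaternion algebra $B$ over $\QQ$. We call $A$ \emph{genuine} if over $\Qbar$ it is simple and not isogenous to $\tau(A)$. After an isogeny over $K$, a maximal order $\calO\subseteq B$ acts on $A$. The Tate module then gives representations
\[
\rho_A\colon\Gal_K\to\widehat{\calO}^\times,\qquad
\overline\rho_{A,\ell}\colon\Gal_K\to\GL_2(\FF_\ell)\quad(\ell\text{ split in }B)
\]
with cyclotomic determinant. Our main result is the following.

\begin{theoremA}
There is an effectively computable absolute constant $\kappa$ with the following property. Let $K$ be an imaginary quadratic field of discriminant $-\Delta$, and let $A$ be a genuine QM surface over $K$, with quaternion algebra of discriminant $D$. Then the following statements hold.
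\begin{enumalph}
\item We have $D\le\Delta^\kappa$.
\item The representation $\overline\rho_{A,\ell}$ is surjective for every prime $\ell>\Delta^\kappa$.
\item The index of $\rho_A(\Gal_K)$ in $\widehat\calO^\times$ is bounded in terms of $K$ alone, and $\End(A)$ belongs to a finite set of rings depending only on $K$.
\end{enumalph}
\end{theoremA}

There are infinitely many genuine surfaces, even up to twist, as soon as neither $2$ nor $3$ splits in $K$ (Remark \ref{rmk:infinite}). The theorem is unconditional and does not assume that $A$ is modular. We deduce it from a statement about quadratic points on Atkin--Lehner quotients of Shimura curves (Theorem \ref{thm:points}), which also applies to surfaces that acquire QM only over an extension.

We do not prove Taylor's conjecture. Nor do we treat twists of base change, such as the surface of discriminant $15$ in \cite{CDPSV}, for which our method gives nothing (Remark \ref{rmk:limits}). Part (c) is not effective.

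Isogeny characters were used by Mazur \cite{Mazur} for elliptic curves, and for QM surfaces by Jordan \cite{Jordan}, Arai--Momose \cite{AM}, and Rotger--de Vera-Piquero \cite{RdV}. Recently Florit \cite{Florit} has used images contained in nonsplit Cartan subgroups to recognize QM surfaces. Arguments with characters do not reach \emph{normalizers} of Cartan subgroups, and they are obstructed by CM points when $K$ has class number one. Theorem A includes both cases.

We compare upper and lower bounds for a height, as Bilu--Parent \cite{BP} do, and the lower bound comes from the period theorem of Gaudron--R\'emond \cite{GR}. The idea of twisting by the character of $K$ to change a root number is taken from work of Ellenberg \cite{Ellenberg} and Le Fourn \cite{LeFourn} on $\QQ$-curves. Their arguments use cusps, and our curves have none. We use instead the inequality of Mumford \cite{Mumford}, which Parent \cite{Parent} combined with a quotient of rank zero to bound heights of quadratic points on $X_0(p)$. To get a bound strong enough to contradict the period theorem, we read the series for central $L$-values as identities between Hecke correspondences. Root number $-1$ gives an identity with \emph{nonnegative} coefficients, which turns Mumford's upper bound into a two-sided bound on average. The twisted $L$-value then forces a genuine point to have very small N\'eron--Tate height, and this contradicts adjunction.

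\subsection*{Contents}
Section \ref{sec:curves} introduces the curves and states the theorem on their points, and Section \ref{sec:forms} describes their Jacobians. The estimates for Green functions and heights occupy Sections \ref{sec:green}--\ref{sec:heights}, and the period theorem is applied in Section \ref{sec:periods}. The central argument is in Section \ref{sec:twisting}. We prove Theorem A in Section \ref{sec:images}, and end in Section \ref{sec:conjectures} with consequences for Bianchi newforms and for Coleman's conjecture.

\section{Shimura curves}\label{sec:curves}

We first fix notation; a general reference is Voight \cite[Chapter 43]{Voight}. Let $B$ be the indefinite quaternion algebra of discriminant $D>1$, with maximal order $\calO$, and let $\omega(D)$ be the (even) number of primes dividing $D$. Until Section \ref{sec:images}, we let $K$ be any quadratic field, with character $\chi$ of conductor $\Delta$, such that
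\begin{equation}\label{eqn:sign}
\text{an odd number of the places in }\{\infty\}\cup\{p\mid D\}\text{ do not split in }K.
\end{equation}

We consider curves of the following types. Except at level one, $\ell\ge5$ is a prime not dividing $D\Delta$, and $G$ is a subgroup of $\GL_2(\FF_\ell)$.
\[
\begin{tabular}{l|l|ccc}
Type & $G$ & $N$ & $N_0$ & $\Theta$\\ \hline
Level one & none; we put $\ell=1$ & $D$ & $D$ & $\Delta$\\
Borel & a Borel subgroup & $\ell$ & $D\ell$ & $D\Delta$\\
Cartan & normalizer of a split or nonsplit Cartan & $\ell^2$ & $D\ell^2$ & $D\Delta$
\end{tabular}
\]
We write $a\lesssim b$ if $a\le c(\epsilon)\Theta^{c}N^\epsilon b$ for every $\epsilon>0$, where $c$ is absolute and $c(\epsilon)$ depends only on $\epsilon$. Thus $2^{\omega(D)}\lesssim1$ and $\log N_0\lesssim1$. These constants, and those in $O$ and $\ll$, are effective.

Let $U=\prod_pU_p\cap\widehat B^\times$, where $U_p=B_p^\times$ for $p\mid D$, where $U_\ell$ is the inverse image of $G$ in $\GL_2(\ZZ_\ell)$, and where $U_p=\calO_p^\times$ otherwise. Let $X$ be the canonical model over $\QQ$ of
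\[
B^\times\backslash\calH^\pm\times\widehat B^\times/\widehat\QQ^\times U=\Gamma\backslash\calH .
\]
It is projective and geometrically connected. At level one it is the quotient of the Shimura curve of discriminant $D$ by the full Atkin--Lehner group; we call this curve $X_1$. A point $x\in X(\Qbar)$ determines an abelian surface $A_x$ with an action of $\calO$, up to an isogeny of degree dividing $D^2$. It is a \emph{CM point} if $A_x$ is not simple.

\begin{theorem}\label{thm:points}
There is an effectively computable absolute constant $\kappa_0$ with the following property. Suppose that \eqref{eqn:sign} holds, and that $P\in X(K)$ is a non-CM point such that $A_P$ and $A_{\tau P}$ are not isogenous over $\Qbar$. Then $N\le\Theta^{\kappa_0}$.
\end{theorem}

The proof ends in Section \ref{sec:twisting}.

For $\gamma\in\Gamma$ the number $\tr(\gamma)^2/\nrd(\gamma)$ is an integer, since $U$ is compact modulo the centre. So a nontrivial element of $\Gamma$ is either elliptic of order $2$, $3$, $4$, or $6$, or hyperbolic with translation length $\gg1$. Let $e_z$ be the order of the stabilizer at a point $z$ of $X$, and put $a_z=1-1/e_z$. The \emph{Hodge class} is the $\QQ$-divisor class
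\[
\calL=K_X+\sum_za_zz .
\]
Its degree $V$ is $2^{-\omega(D)}\varphi(D)/6$ times the index of $G$, so $N\lesssim V\lesssim N$. Put $\xi=\calL/V$.

Let $\calJ=\Jac(X)(\Qbar)\otimes\RR$, with its N\'eron--Tate inner product. We regard a point $x$ as a vector of $\calJ$ through the class of $x-\xi$. This gives a meaning to $\langle x,x'\rangle$ and $\|x\|$.

Let $w$ be the Atkin--Lehner involution at $\ell$ in the Borel type, and the identity in the other types. For $m$ prime to $D\ell$, let $T_m$ be the usual Hecke correspondence, of degree $\sigma(m)$. Put $T_p=1$ for $p\mid D$. Put $T_\ell=-w$ in the Borel type and $T_\ell=0$ in the Cartan type. Extend the definition to all $m$ so that
\begin{equation}\label{eqn:hecke}
T_aT_m=\sum_{j\mid(a,m),\ (j,D\ell)=1}j\,T_{am/j^2}.
\end{equation}
These operators and $w$ are defined over $\QQ$, commute, and are self-adjoint on $\calJ$. The Weil bound gives $\|T_m\|\le d(m)\sqrt m$, where $d$ is the divisor function. For $m$ prime to $\ell$, the correspondence $T_m$ is effective of degree at most $\sigma(m)$. It is unramified in the orbifold sense, so it multiplies $\xi$ by its degree. Hence the vector $T_mx$ is the sum of the vectors attached to the points of the divisor $T_mx$. The same applies to $w$.

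\section{Newforms and root numbers}\label{sec:forms}

By the Jacquet--Langlands correspondence and Faltings' isogeny theorem, $\Jac(X)$ is isogenous over $\QQ$ to a product of abelian varieties $A_f$, compatibly with Hecke operators. Here $f$ is a classical newform of weight $2$ and trivial character, of level exactly divisible by each $p\mid D$, with $a_p(f)=1$ for these $p$. Write
\[
\calJ=\calJ^{\new}\oplus\calJ^{\old},
\]
where $\calJ^{\new}$ comes from the forms of level $N_0$ and $\calJ^{\old}$ from all others. The sum is orthogonal and stable under Galois and Hecke operators. Put $\eta=\chi(N_0/D)$.

\begin{proposition}\label{prop:forms}
Let $f$ be a newform that occurs in $\calJ^{\new}$. The following statements hold.
\begin{enumalph}
\item On the $f$-eigenspace, $w$ acts by a sign $w_f$, and $T_m$ acts by $a_m(f)$ for all $m\ge1$.
\item The root number of $f$ is $-w_f$, and that of $f\otimes\chi$ is $\eta w_f$.
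\item Let $\psi\in\{1,\chi\}$ and $P\in X(K)$. If $L(f\otimes\psi,1)\ne0$, then the $f$-component of $P+\psi(\tau)\,\tau P$ is zero.
\end{enumalph}
\end{proposition}

\begin{proof}
Let $\pi$ be an infinite-dimensional irreducible representation of $\PGL_2(\QQ_\ell)$. The dimension of its space of invariants is as follows.
\begin{equation}\label{eqn:table}
\begin{tabular}{l|cccc}
Conductor of $\pi$ & $\GL_2(\ZZ_\ell)$ & Borel & split Cartan type & nonsplit Cartan type\\ \hline
$1$ & 1&2&2&1\\
$\ell$ & 0&1&1&0\\
$\ell^2$, root number $+1$ & 0&0&1&1
\end{tabular}
\end{equation}
It is zero for all other $\pi$. The first three columns are newform theory, since the split normalizer is conjugate to the extension of $\Gamma_0(\ell^2)$ by its Atkin--Lehner involution. The last column is the first plus the third minus the second, by the character relation of Chen and de Smit--Edixhoven \cite{Chen,dSE}. This proves (a), and shows that the local root number at $\ell$ is $w_f$.

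The local root number of $f$ is $-1$ at $\infty$ and at each $p\mid D$, so the global one is $-w_f$. For the base change of $f$ to $K$, the local root number is $-1$ at each place above $\infty$ or $D$, and the places above $\ell$ together contribute $\eta$. By \eqref{eqn:sign} the product is $-\eta$, which gives (b).

In (c), the theorem of Kolyvagin--Logachev \cite{KL} (see also \cite[Corollary 14.3]{Kato}) says that $A_{f\otimes\psi}(\QQ)$ is finite. So the $\psi$-part of $A_f(K)\otimes\RR$ vanishes.
\end{proof}

We write $N_\psi$ for the level of $f\otimes\psi$. It is $N_0$ or $N_0\Delta^2/(D,\Delta)$, independently of $f$, so $N\le N_\psi\lesssim N$. The coefficients of $f\otimes\psi$ are $\psi(m)a_m(f)$. If $\varepsilon$ is its root number, then for every $Y>0$ we have the classical series
\begin{equation}\label{eqn:afe}
L(f\otimes\psi,1)=\sum_{m\ge1}\frac{\psi(m)a_m(f)}m\left(e^{-2\pi m/Y}+\varepsilon\,e^{-2\pi mY/N_\psi}\right).
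\end{equation}

\section{Green functions}\label{sec:green}

We give $\calL$ its standard adelic metric. On $X_1$ this is the hyperbolic metric at $\infty$, and at the finite places it is defined by the relative dualizing sheaf of Drinfeld's moduli stack over $\ZZ$. On $X$ we take the pullback. Let $h$ be the associated absolute height, and let $\xi^2$ be the arithmetic self-intersection of $\xi$. We use two known facts:
\begin{equation}\label{eqn:known}
h(x)=\hF(A_x)+O(\log D),\qquad V\xi^2=O(\log D).
\end{equation}
Here $\hF$ is the stable Faltings height. The first is the integral Kodaira--Spencer comparison \cite[Theorem 1.1]{Yuan}. The second follows from the formula of Kudla--Rapoport--Yang \cite[Theorem 1.0.5]{KRY}, since $V\xi^2$ is unchanged by pullback.

For a place $v$ of $\QQ$, let $\mu_v$ be the curvature of $\xi$, a probability measure on the complex or Berkovich curve over $\CC_v$. Let $g_v(x,y)$ be the symmetric Green function determined by
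\[
dd^cg_v(x,\cdot)=\mu_v-\delta_x,\qquad\int g_v(x,y)\,d\mu_v(y)=0
\]
(see \cite{Zhang,Thuillier} for finite $v$). If $t$ is a local parameter at $x$ and $e=e_x$, then $s_t=(dt/e)^e/t^{e-1}$ generates $\calL^{\otimes e}$ at $x$. The number
\[
r_v(x)=\lim_{y\to x}\bigl(g_v(x,y)+\log|t(y)|_v\bigr)-\log\|s_t\|_v(x)
\]
does not depend on $t$.

\begin{proposition}\label{prop:green}
There are numbers $0\le C_v\lesssim1$, with $C_v=0$ for finite $v\nmid D\ell$, such that the following statements hold for distinct $x,y\in X(\QQ_v^{\textup{al}})$.
\begin{enumalph}
\item We have $g_v(x,y)\ge-C_v/N$.
\item We have $r_v(x)\ge-C_v$.
\item If $e_x=1$, then $r_v(x)\le C_v+\sum_za_z\,g_v(x,z)$.
\end{enumalph}
\end{proposition}

\begin{proof}
Choose $n\in\{3,4\}$ prime to $v$. Let $Y_1$ be the geometrically connected Shimura curve given by the norm one units of $\calO$ congruent to $1$ modulo $n$. Let $Y\to Y_1$ be the \'etale cover given by those units that lie in $G$ modulo $\ell$. These groups are torsion free, and over $\Qbar$ we have $X=Y/\Sigma$ with $\#\Sigma\ll2^{\omega(D)}\lesssim1$. The genus of $Y$ is at least $2$, and is both $\lesssim N$ and $\gtrsim N$. In particular a nontrivial element of $\Sigma$ has $\lesssim N$ fixed points.

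Define $\mu_Y$, $g_Y$, and $r_Y$ by pulling back the metric. If $\tilde x,\tilde y$ lie above $x,y$, then
\[
g_v(x,y)=\sum_{\gamma\in\Sigma}g_Y(\gamma\tilde x,\tilde y),\qquad
r_v(x)=e_x\,r_Y(\tilde x)+\sum_{\gamma\tilde x\ne\tilde x}g_Y(\tilde x,\gamma\tilde x).
\]
A point above $z$ is fixed by $e_z-1$ nontrivial elements. So it suffices to prove on $Y$ that
\begin{equation}\label{eqn:three}
g_Y\ge-C/N,\qquad|r_Y|\le C,\qquad g_Y(x,\gamma x)\le C+\sum_{\gamma z=z}g_Y(x,z)\quad(\gamma x\ne x),
\end{equation}
with $C\lesssim1$, and with $C=0$ for finite $v\nmid D\ell$.

\emph{The archimedean place.} Let $k_t$ be the heat kernel of $Y$ and $a$ its area, so that
\[
g_Y=2\pi\int_0^\infty(k_t-1/a)\,dt.
\]
The injectivity radius of $Y$ is $\gg1$. Its first nonzero eigenvalue is at least $3/16$, by the theorems of Selberg and Jacquet--Langlands. Hence $k_t-1/a=O(e^{-3t/16})$ for $t\ge1$. Comparing with the heat kernel of $\calH$ for $t\le1$, we get
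\[
g_Y(x,y)=\log^+\bigl(1/\operatorname{dist}(x,y)\bigr)+O(1).
\]
This bounds $r_Y$. Using $k_t\ge0$ for $t\le6\log a$, we also get $g_Y\ge-O(\log a)/a$.

If $\operatorname{dist}(x,\gamma x)$ exceeds a small absolute constant, then $g_Y(x,\gamma x)=O(1)$. Otherwise $\gamma$ lifts to a rotation of order at most $6$, whose centre $z$ has $\operatorname{dist}(x,z)\ll\operatorname{dist}(x,\gamma x)$, so that $g_Y(x,\gamma x)\le g_Y(x,z)+O(1)$. In both cases the lower bound for $g_Y$ takes care of the remaining fixed points, and \eqref{eqn:three} follows.

\emph{Finite places: reduction to a bound on boundary points.} Let $v=p$. Below we partition $Y(\QQ_p^{\textup{al}})$ into open discs, which are permuted by $\Sigma$ and miss the support of $\mu_Y$. Each has a coordinate $t$ identifying it with the open unit disc, with $\log\|dt\|=0$ if $p\ne\ell$ and $\log\|dt\|=3\log\ell$ if $p=\ell$. Let $\zeta_x$ be the boundary point of the disc containing $x$. Put $\delta(x,y)=-\log|t(x)-t(y)|$ if $x$ and $y$ lie in the same disc, and $\delta(x,y)=0$ otherwise. Then
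\[
g_Y(x,y)=\delta(x,y)+g_Y(\zeta_x,\zeta_y).
\]

Suppose that $\gamma\ne1$ stabilizes a disc. Weierstrass preparation gives
\[
\gamma(t)-t=c\,u(t)\prod_z(t-t(z)),
\]
where $u$ is a unit and $z$ runs over the fixed points in the disc. We have $|c|\ge|p|$, since by Minkowski's argument an automorphism of finite order congruent to the identity modulo a smaller element is trivial. If $p\nmid D\ell$, then $Y$ has good reduction and $\gamma$ is nontrivial on the special fibre, so $|c|=1$. Thus, whether or not $\gamma$ stabilizes the disc of $x$, we have
\[
\delta(x,\gamma x)\le\log p+\sum_{\gamma z=z}\delta(x,z),
\]
and the term $\log p$ can be omitted if $p\nmid D\ell$. So \eqref{eqn:three} will follow from
\begin{equation}\label{eqn:boundary}
-C/N\le g_Y(\zeta_x,\zeta_y)\le C .
\end{equation}
By the minimum principle, applied in each variable, the lower bound need only be checked on the support of $\mu_Y$.

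\emph{The case $p\nmid D\ell$.} We take the residue discs. Their common boundary point supports $\mu_Y$, so $g_Y(\zeta_x,\zeta_y)=0$.

\emph{The case $p\mid D$.} By the theorem of \v Cerednik--Drinfeld \cite{BC}, $Y$ has a regular semistable model over an unramified extension of $\ZZ_p$, with rational components and $(p+1)$-regular dual graph. We take the components of the complement of the skeleton as our discs. The measure $\mu_Y$ is uniform on the $\nu$ vertices, and $(p-1)\nu=2g(Y)-2\gtrsim N$.

Apart from $\pm(p+1)$, the eigenvalues of the adjacency matrix $\mathsf A$ come from cusp forms of weight $2$, and so have absolute value at most $2\sqrt p$. Hence the nonnegative matrix $\mathsf P=\frac12(1+\mathsf A/(p+1))$ has norm at most $0.98$ on functions of mean zero. On vertices we have
\[
g_Y=\frac{\log p}{2(p+1)}\sum_{k\ge0}\Bigl(\mathsf P^k-\frac1\nu\Bigr).
\]
Each entry of the $k$th term is at least $-1/\nu$, and has absolute value at most $0.98^k$. This proves \eqref{eqn:boundary} on vertices. The edges have length $\log p$ and $g_Y$ has slopes at most $1$, so \eqref{eqn:boundary} holds on the whole skeleton.

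\emph{The case $p=\ell$.} Now $Y_1$ has a smooth model carrying a universal abelian scheme. Consider a closed disc of radius $|\ell|^3$ in $Y_1$, with ring of integral functions $R$. Over $R$ the abelian scheme is constant modulo $\ell^3$. So, after extending scalars, an $\ell$-torsion point at the centre gives a point modulo $\ell^3$, which we lift to a section $s$ over $R$. Then $\ell s$ lies in the formal group of $\ell^3R$. By the logarithm, it is $\ell$ times a point $s'$ of the formal group of $\ell^2R$, and $s-s'$ is a torsion section through the given point. Therefore $Y\to Y_1$ splits over the disc. We take as our discs the components above the open discs of radius $|\ell|^3$.

Let $Y'\to Y$ be the connected curve of full level $\ell$, of degree $\ell^3-\ell$ over $Y_1$. Drinfeld level structures give it a regular model over an unramified extension of $\ZZ_\ell[\zeta_\ell]$. The special fibre is reduced and consists of $\ell+1$ Igusa curves $Z_i$, any two of which have the same intersection number $i_0\ge1$. This is \cite[Theorem 13.7.6]{KM}, which carries over to Shimura curves by Serre--Tate theory; compare \cite{Buzzard,Carayol}.

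The measure $\mu_{Y'}$ is uniform on the points $\zeta_i$ corresponding to the $Z_i$. The model function $\phi_i\ge0$ of the divisor $Z_i$ has mean $\log\ell/(\ell^2-1)$, and
\[
dd^c\phi_i=i_0(\ell+1)(\mu_{Y'}-\delta_{\zeta_i}).
\]
Hence $g_{Y'}\ge-\log\ell/(\ell^3-\ell)$. Summing over fibres gives $g_Y\ge-\log\ell/[Y:Y_1]$, which is the lower bound in \eqref{eqn:boundary}. Summing again shows that $g_Y$ is at most $\log\ell$ plus the Green function of $Y_1$. The latter is at most $3\log\ell$ at the images of $\zeta_x,\zeta_y$, which gives the upper bound.
\end{proof}

\section{Heights}\label{sec:heights}

Put $H(x)=1+|h(x)|$. The Faltings height is bounded below, and changes by at most $\frac12\log n$ under an isogeny of degree $n$. So by \eqref{eqn:known} we have $h\ge-O(\log D)$. Moreover $H(x')\lesssim H(x)$ if $x'$ occurs in $T_mx$ or $T_mwx$, for $m\le N$ prime to $\ell$.

\begin{lemma}\label{lem:elliptic}
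We have $\sum_{e_z>1}H(z)\lesssim N^{1/2}$.
\end{lemma}

\begin{proof}
An elliptic point $z$ of $X_1$ is fixed by an element $\gamma\in\calO$ of norm $m\mid D$ with $m\mid\tr\gamma$. So it has CM by an order of conductor at most $2$ in a field $k=\QQ(\sqrt{-m'})$ with $m'\mid3D$. There are $O(2^{\omega(D)})$ such fields. By Eichler's embedding formula each accounts for $O(2^{\omega(D)}h_k)$ points, where $h_k$ is the class number.

The surface $A_z$ has an isogeny of bounded degree to a product of two elliptic curves with CM by the maximal order of $k$. For such a curve $E$, the Chowla--Selberg formula and the trivial bounds for $L(1,\chi_k)$ and $L'(1,\chi_k)$ give
\[
h_k\,(1+|\hF(E)|)\ll D^{1/2}\log^2D.
\]
This proves the lemma at level one.

A nontrivial semisimple element of $\PGL_2(\FF_\ell)$ fixes at most two cosets of a Borel subgroup. The number of cosets of any subgroup that it fixes is at most the order of its centralizer, and so at most $2(\ell+1)$. Thus $O(N^{1/2})$ elliptic points of $X$ lie over each elliptic point of $X_1$.
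\end{proof}

\begin{proposition}\label{prop:heights}
Let $x,x'\in X(\Qbar)$ be distinct. The following statements hold.
\begin{enumalph}
\item We have $\langle x,x'\rangle\lesssim(H(x)+H(x'))/N$.
\item We have $\|x\|^2\lesssim H(x)$.
\item If $e_x=1$, then $H(x)\lesssim1+\|x\|^2+N^{1/4}\|x\|+N^{-1/2}H(x)$.
\item We have $\|x^{\old}\|^2\lesssim N^{-1/2}H(x)$.
\end{enumalph}
\end{proposition}

Part (a) is Mumford's inequality. It bounds $\langle x,x'\rangle$ from above only.

\begin{proof}
Let $g(x,x')$ and $r(x)$ be the sums over $v$ of $g_v$ and $r_v$, averaged over the embeddings of a field of definition. The divisor $x$, with the Green functions $g_v(x,\cdot)$, has the same curvature as $\xi$ at every place. So the Hodge index theorem of Faltings--Hriljac \cite[Section 5]{Zhang} gives
\begin{align}
\langle x,x'\rangle&=\frac{h(x)+h(x')}V-\xi^2-g(x,x'),\label{eqn:hodge}\\
\|x\|^2&=\Bigl(e_x+\frac2V\Bigr)h(x)-\xi^2-r(x).\label{eqn:adj}
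\end{align}
In the second line we used that the self-intersection of $x$ is $r(x)-e_xh(x)$, by the definition of $r_v$. Now (a) and (b) follow from \eqref{eqn:known} and Proposition \ref{prop:green}(a),(b).

Let $R=\sum_za_zz\in\calJ$. By (a), (b), and Lemma \ref{lem:elliptic},
\[
\|R\|^2\lesssim\sum_{e_z>1}H(z)+\frac1N\Bigl(\sum_{e_z>1}H(z)\Bigr)^2\lesssim N^{1/2}.
\]
Insert Proposition \ref{prop:green}(c) in \eqref{eqn:adj}, and evaluate each $g(x,z)$ by \eqref{eqn:hodge}. We find
\[
h(x)-\|x\|^2+\langle x,R\rangle\lesssim1+N^{-1/2}H(x),
\]
and (c) follows by the Cauchy--Schwarz inequality.

For (d) there is nothing to prove at level one. Otherwise we exhibit a map $\phi$ onto $\calJ^{\old}$ with $\phi^t\phi\gg\ell$, so that
\[
\|x^{\old}\|^2\ll\|\phi^tx\|^2/\ell.
\]
In each case surjectivity follows from injectivity and the table \eqref{eqn:table}. Let $\alpha$ denote the projection to $X_1$.
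\begin{itemize}
\item In the nonsplit Cartan type take $\phi=\alpha^*$. Then $\phi^t\phi=\deg\alpha$.
\item In the Borel type take $\phi=(\alpha^*,w\alpha^*)$. Then $\phi^t\phi$ has $\ell+1$ on the diagonal and the $\ell$th Hecke operator of $X_1$ off it. So it is at least $\ell+1-2\sqrt\ell$.
\item In the split Cartan type take the correspondence from the Borel curve that sends a line in $\FF_\ell^2$ to the $\ell$ unordered pairs of lines containing it. Then $\phi^t\phi=\ell-1+\alpha^*\alpha_*$.
\end{itemize}
The vector $\phi^tx$ is made up of one or two points, on $X_1$ or on the Borel curve, with $H\lesssim H(x)$. Part (b) for those curves gives $\|\phi^tx\|^2\lesssim H(x)$. Since $\ell\ge N^{1/2}$, this proves (d).
\end{proof}

\section{A lower bound from periods}\label{sec:periods}

We recall the period theorem of Gaudron--R\'emond \cite[Th\'eor\`eme 1.2]{GR}. Let $\mathcal A$ be a polarized abelian variety over a number field $L\subseteq\CC$ of degree $d$. Let $\omega$ be a nonzero period, and let $\mathcal A_\omega$ be the smallest abelian subvariety of $\mathcal A_\CC$ whose tangent space contains $\omega$. Then
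\begin{equation}\label{eqn:period}
(\deg\mathcal A_\omega)^{1/\dim\mathcal A_\omega}\le c(\dim\mathcal A)\,d\,\|\omega\|^2\max\bigl(1,\hF(\mathcal A),\log(d\|\omega\|^2)\bigr),
\end{equation}
with an explicit constant. In this section only, $\|\cdot\|$ is the norm given by the polarization.

\begin{proposition}\label{prop:lower}
If $P\in X(K)$ is not a CM point, then $N^{1/2}\lesssim H(P)$.
\end{proposition}

\begin{proof}
Lifting $P$ to a fine moduli scheme, we get a model $A$ of $A_P$ over a number field $L\subseteq\CC$ of degree $\lesssim1$, with an action of $\calO$ and a principal polarization. Identify $H_1(A,\ZZ)$ with $\calO$ as a left module. After a quadratic extension, $\Gal_L$ acts on $A[\ell]=\calO/\ell\calO$ by right multiplication through a Borel or Cartan subalgebra. Let $R\subseteq\calO$ be the inverse image of this subalgebra, and put $R=\calO$ at level one. It is an order of reduced discriminant $N_0$. The subgroup $R/\ell\calO$ is Galois stable, so there is an isogeny $A'\to A$ over $L$, of degree $N_0/D$, with $H_1(A',\ZZ)=R$. We pull back the polarization.

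Since $P$ is not a CM point, the Hodge group is the norm one group of $B$, acting on the right. Identify $B\otimes\RR$ with $\M_2(\RR)$ so that the complex structure is right multiplication by the standard rotation. Then $\|u\|^2=\tr(u^tSu)$ for a positive definite matrix $S$. Put $|b|^2=\tr(b^tb)$. Right multiplication by $b$ has Hilbert--Schmidt norm $\sqrt2\,|b|$, and $\|ub\|\le\|u\|\,|b|$. For $|\cdot|$, the covolume of an order is its reduced discriminant. For $\|\cdot\|$, the covolume of $\calO$ is $1$.

Choose a basis $\omega_1,\dots,\omega_4$ of $R$ with $\prod_i\|\omega_i\|\ll N_0/D$. The unit vectors $\omega_i/\|\omega_i\|$ then have determinant $\gg1$, so
\begin{equation}\label{eqn:HS}
\sum_i\|\omega_ib\|^2/\|\omega_i\|^2\gg|b|^2\qquad(b\in\M_2(\RR)).
\end{equation}
The inclusion $\omega_i\calO\subseteq\calO$ gives $D\|\omega_i\|^4\ge1$. Hence $\lambda=\max_i\|\omega_i\|$ is $\ll N_0$.

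Polarize $\mathcal A=(A')^4$ by using $\lceil\lambda^2/\|\omega_i\|^2\rceil$ times the polarization on the $i$th factor. The period $\omega=(\omega_1,\dots,\omega_4)$ has $\|\omega\|^2\le8\lambda^2$. The smallest Hodge substructure containing it is $\omega B$, so $\mathcal A_\omega$ is the surface with period lattice $\omega B\cap R^4=\omega R$. Its degree is twice the covolume of this lattice, which is $\gg\lambda^4N_0$ by \eqref{eqn:HS}. Now \eqref{eqn:period} and \eqref{eqn:known} give $\lambda^2N_0^{1/2}\lesssim\lambda^2H(P)$.
\end{proof}

\section{Twisting}\label{sec:twisting}

Let $P$ be as in Theorem \ref{thm:points}. Put
\[
\mathcal S=\{P,\ wP,\ \tau P,\ w\tau P\},\qquad H=H(P),\qquad y=N^{1/10}.
\]
We first use the forms of root number $-1$ to make Mumford's inequality two-sided.

\begin{proposition}\label{prop:middle}
For $x,x'\in\mathcal S$ we have
\[
\sum_{y<m\le N/y}\frac{|\langle x,T_mx'\rangle|}m\lesssim y^{-1/2}H .
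\]
\end{proposition}

\begin{proof}
Let $n_m=1$ if the part of $m$ prime to $D$ is a square, and $n_m=0$ otherwise. We claim that for $m$ prime to $\ell$, the point $x$ occurs in the divisor $T_mx'$ at most $n_m$ times. If it occurs at all, then $x'\in\{x,wx\}$ by our hypothesis on $P$. Write $x=[z,g]$ adelically. The stabilizer of $z$ in $B^\times$ is $\QQ^\times$, so $[z,g']=x$ only if $g'\in g\widehat\QQ^\times U$. Thus $x'=x$, and only the scalar coset of $T_m$ contributes. This proves the claim.

By Proposition \ref{prop:heights}(a),(b), there is therefore a number $0<C\lesssim H$ such that
\[
\langle x,T_mx'\rangle\le u_m:=C\bigl(n_m+\sigma(m)/N\bigr)
\]
for all $m<N$ and all $x,x'\in\mathcal S$. (If such an $m$ is not prime to $\ell$, then $T_m=0$.) Consequently
\begin{equation}\label{eqn:abs}
|\langle x,T_mx'\rangle|+|\langle x,T_mwx'\rangle|\le4u_m-\langle x,(1+w)T_mx'\rangle .
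\end{equation}

Put $c_m=e^{-2\pi my/N_0}-e^{-2\pi m/y}$. Then
\[
0\le c_m\le\min\bigl(2\pi m/y,\ e^{-2\pi my/N_0}\bigr),
\]
and $c_m\gg1$ for $y<m\le N/y$. Consider the operator
\[
Z=(1+w)\sum_{m\ge1}\frac{c_m}mT_m .
\]
It vanishes on $\calJ^{\new}$. This is clear if $w_f=-1$. If $w_f=1$, then $f$ has root number $-1$, and the sum acts by $L(f,1)=0$, by \eqref{eqn:afe} with $Y=N_0/y$. The Weil bound gives $\|Z\|\lesssim(N/y)^{1/2}$. So by Proposition \ref{prop:heights}(d),
\[
|\langle x,Zx'\rangle|\lesssim y^{-1/2}H.
\]
The terms with $m\ge N$ contribute $\lesssim H/N$, by exponential decay.

Multiply \eqref{eqn:abs} by $c_m/m$ and sum over $m<N$. It remains only to bound $\sum c_mu_m/m$. We have $\sum_mc_m\sigma(m)/m\lesssim N/y$. Since $c_m\ll(m/y)^{1/2}$, we also have
\[
\sum_{m<N}\frac{c_mn_m}m\ll y^{-1/2}\log N\prod_{p\mid D}(1-p^{-1/2})^{-1}\lesssim y^{-1/2}.\qedhere
\]
\end{proof}

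Next we use the forms of root number $+1$. Define
\[
v_1=(1-w)(P+\tau P),\qquad v_\chi=(1+\eta w)(P-\tau P).
\]

\begin{proposition}\label{prop:small}
For $\psi\in\{1,\chi\}$ we have $\|v_\psi\|^2\lesssim y^{-1/2}H$.
\end{proposition}

\begin{proof}
Write $v=v_\psi$ and $W(m)=e^{-2\pi m/\sqrt{N_\psi}}$, and put
\[
E=\sum_{m\ge1}\frac{\psi(m)W(m)}mT_m.
\]
If $\varepsilon$ is the root number of $f\otimes\psi$, then $(1+\varepsilon)E$ acts on the $f$-eigenspace by $L(f\otimes\psi,1)$, by \eqref{eqn:afe}. So Proposition \ref{prop:forms} gives
\begin{equation}\label{eqn:kill}
E\,v^{\new}=0 .
\end{equation}

The terms of $E$ with $1<m\le y$ are not covered by Proposition \ref{prop:middle}, and we remove them with a mollifier. Let $\mu$ be the M\"obius function, and put
\[
M=\sum_{a,e}\frac{\mu(a)\psi(a)\psi(e)^2}{ae}\,T_a,
\]
summed over pairs with $ae\le y$ squarefree and $e$ prime to $D\ell$. By \eqref{eqn:hecke} we have
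\[
ME=\sum_{n\ge1}\frac{b_n\psi(n)}nT_n,\qquad
b_n=\sum_{a\mid n}\mu(a)\sum_{j,e}\frac{\mu(j)\psi(je)^2}{je}\,W(jn/a),
\]
where now $aje\le y$ is squarefree and $je$ is prime to $D\ell$. In particular
\begin{equation}\label{eqn:bn}
|b_n|\ll d(n)(\log N)^2\,W(n/y).
\end{equation}

Suppose that $n\le y$. Then $W(jn/a)=1+O(y^2N^{-1/2})$. Replace $W$ by $1$ and group the terms by $k=je$. Since $\sum_{j\mid k}\mu(j)=0$ for $k>1$, what is left is $\sum_{a\mid n}\mu(a)$. Thus $|b_1-1|$, and $|b_n|$ for $1<n\le y$, are all $\lesssim y^2N^{-1/2}$.

Now expand $\langle v,MEv\rangle-\|v\|^2$, recalling that $\|v\|^2\lesssim H$.
\begin{itemize}
\item The terms with $n\le y$ contribute $\lesssim y^{5/2}N^{-1/2}H=N^{-1/4}H$, by the Weil bound.
\item The terms with $y<n\le N/y$ contribute $\lesssim y^{-1/2}H$, by \eqref{eqn:bn} and Proposition \ref{prop:middle}.
\item The terms with $n>N/y$ contribute $\lesssim H/N$, by the exponential decay in \eqref{eqn:bn}.
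\end{itemize}
On the other hand, \eqref{eqn:kill} and Proposition \ref{prop:heights}(d) give
\[
|\langle v,MEv\rangle|\le\|M\|\,\|E\|\,\|v^{\old}\|^2\lesssim y^{1/2}N^{1/4}N^{-1/2}H=N^{-1/5}H .
\]
Since $y^{-1/2}=N^{-1/20}$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:points}]
We have $v_1+v_\chi=2(P-Q)$, where $Q=w\tau P$ if $\eta=1$ and $Q=wP$ if $\eta=-1$. In the first case $Q\ne P$ by hypothesis. The second case arises only in the Borel type, and there $Q\ne P$ because the fixed points of $w$ are CM points. So Propositions \ref{prop:small} and \ref{prop:heights}(a) give
\[
\|P\|^2\le\|P-Q\|^2+2\langle P,Q\rangle\lesssim N^{-1/20}H .
\]
By Proposition \ref{prop:lower} we have $1\lesssim N^{-1/2}H$ and $N^{1/4}\lesssim H^{1/2}$. Hence Proposition \ref{prop:heights}(c) yields
\[
H\lesssim N^{-1/40}H .
\]
Taking $\epsilon=1/80$, we get $N^{1/80}\ll\Theta^c$. As $\Theta\ge3$, this proves the theorem.
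\end{proof}

\begin{remark}\label{rmk:limits}
At level one and in the Cartan type we have $w=1$, so all the information comes from $P-\tau P$. If $P$ is rational over $\QQ$, this vector is zero. That case is the analogue of Serre's original question over $\QQ$. If \eqref{eqn:sign} fails, the twisted root numbers are also $-1$, and again we learn nothing.
\end{remark}

\section{Galois images}\label{sec:images}

We now return to an imaginary quadratic field $K$ and a genuine QM surface $A$ over it.

\begin{proof}[Proof of Theorem A]
The algebra $B$ acts on the tangent space of $A$, so $K$ splits $B$. Thus no prime dividing $D$ splits in $K$, and \eqref{eqn:sign} holds. Replace $A$ by an isogenous surface with $\End(A)=\calO$. It gives a point of $X_1(K)$ to which Theorem \ref{thm:points} applies. So $D\le\Delta^{\kappa_0}$, which is (a).

Let $\ell\ge5$ be a prime not dividing $D\Delta$, and suppose that $\overline\rho_{A,\ell}$ is not surjective. Its determinant is surjective. By Dickson's classification, the image lies in a Borel subgroup, or lies in the normalizer of a Cartan subgroup, or has order at most $60$ in $\PGL_2(\FF_\ell)$. In the first two cases $A$ gives a $K$-point on the corresponding curve $X$, so $\ell\le(D\Delta)^{\kappa_0}$.

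In the third case we argue as Serre does for elliptic curves. The surface $A$ has potentially good reduction, so it has good reduction at $\ell$ over $K(A[3])$. Hence there is an extension of $\QQ_\ell$, of degree at most an absolute constant $c$, over which $A$ has good reduction and Galois acts on $A[\ell]$ by scalars. The $\ell$-divisible group of $A$ is the square of a group of dimension $1$ and height $2$. If this group is ordinary, then inertia acts trivially on its \'etale quotient, and so on $A[\ell]$ and on the $\ell$th roots of unity. This forces $\ell-1\le c$. If it is formal, then its $\ell^2-1$ nonzero $\ell$-torsion points have positive valuations adding up to that of $\ell$. One of them therefore generates a field of absolute ramification index at least $\ell^2-1$, which forces $\ell^2-1\le c(\ell-1)$. This proves (b).

For (c) we may fix $D$, by (a). Let $S$ be the set of primes up to $\max(5,D\Delta,\Delta^\kappa)$, and put $I=\rho_A(\Gal_K)$. For each $\ell\in S$ the $\ell$-adic image is open, by Ohta \cite{Ohta}. Cadoret--Tamagawa \cite[Theorem 1.1]{CT} show that for an $\ell$-adic local system on a curve whose geometric monodromy has perfect Lie algebra, the points of bounded degree with open Galois image have image of bounded index. We apply this on the Shimura curve of level $3$, and conclude that the $\ell$-adic image of $A$ has bounded index.

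The group $\prod_{\ell\in S}\calO_\ell^\times$ has an open subgroup that is a product of pro-$\ell$ groups for distinct $\ell$. So the projection $I_S$ of $I$ to it also has bounded index, and there are finitely many possibilities for $I_S$. For $\ell\notin S$, part (b) and Serre's lemmas \cite[IV, 3.4]{Serre68} show that $I$ contains the factor $\SL_2(\ZZ_\ell)$. Hence $I$ contains
\[
I'=\overline{[I_S,I_S]}\times\prod_{\ell\notin S}\SL_2(\ZZ_\ell),
\]
which is one of finitely many open subgroups of the norm one group of $\widehat\calO$. Since $\nrd(I)$ has index $2$ in $\widehat\ZZ^\times$, the index of $I$ is bounded.

Finally, the closed ring generated by $I'$ contains $m\widehat\calO$ for a bounded integer $m\ge1$. So the period lattice $\Lambda\subseteq B$ of any surface isogenous to $A$ over $K$ satisfies $m\Lambda\calO\subseteq\Lambda\subseteq\Lambda\calO$. Its endomorphism ring therefore contains $m$ times the left order of $\Lambda\calO$, which is maximal. There are finitely many such rings up to isomorphism.
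\end{proof}

\begin{remark}\label{rmk:infinite}
Suppose that neither $2$ nor $3$ splits in $K$. The Shimura curve of discriminant $6$ is the conic $x^2+y^2+3=0$. It has $K$-points, and each of them comes from a QM surface over $K$ \cite{Jordan}. Choose a large prime $p$ that splits in $K$. By weak approximation, infinitely many $K$-points have prescribed ordinary reductions, with different CM fields, at the two primes above $p$. Only finitely many of these are CM points, and the rest are genuine.
\end{remark}

\section{Relation with the conjectures of Taylor and Coleman}\label{sec:conjectures}

We finish with two consequences. The first concerns the newforms with which we began.

\begin{corollary}
Let $F$ be a rational Bianchi newform of weight $2$ and trivial character over $K$, which does not have CM and is not a twist of base change. Suppose that $L(A,s)=L(F,s)^2$ for a QM surface $A$ over $K$. Then the conclusions of Theorem A hold for $A$. In particular, the mod $\ell$ Galois representation of $F$ has image $\GL_2(\FF_\ell)$ for every $\ell>\Delta^\kappa$, whatever the level of $F$.
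\end{corollary}

\begin{proof}
If $A$ were not geometrically simple, it would be geometrically isogenous to the square of a CM elliptic curve, and $F$ would have CM. If $A$ and $\tau(A)$ were geometrically isogenous, their two-dimensional $\ell$-adic representations would agree on an open subgroup, on which they are absolutely irreducible. Then $\tau(F)$ would be a twist of $F$, so $F$ would be a twist of base change, by Lapid--Rogawski \cite{LR}. Hence $A$ is genuine.
\end{proof}

Under Taylor's conjecture, the corollary applies to every such form that has no elliptic curve.

Coleman's conjecture predicts that abelian surfaces over a given number field have only finitely many \emph{geometric} endomorphism rings. Because Theorem \ref{thm:points} concerns the full Atkin--Lehner quotient, it gives a case of this in which the endomorphisms need not be defined over $K$.

\begin{corollary}
Let $K$ be a real or imaginary quadratic field of conductor $\Delta$, and let $A$ be an abelian surface over $K$ that is not geometrically isogenous to $\tau(A)$. Suppose that the geometric endomorphism ring of $A$ is a maximal order in a quaternion algebra whose discriminant $D>1$ satisfies \eqref{eqn:sign}. Then $D\le\Delta^{\kappa_0}$.
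\end{corollary}

\begin{proof}
Choose an isomorphism of $\calO$ with the geometric endomorphism ring. The group $\Gal_K$ changes it by automorphisms of $\calO$, and these act on the Shimura curve through Atkin--Lehner involutions. So $A$ defines a point of $X_1(K)$, and Theorem \ref{thm:points} applies.
\end{proof}

\begin{thebibliography}{CDPSV21}

\bibitem[AM14]{AM} K. Arai and F. Momose, \emph{Algebraic points on Shimura curves of $\Gamma_0(p)$-type}, J. Reine Angew. Math. \textbf{690} (2014).

\bibitem[BC91]{BC} J.-F. Boutot and H. Carayol, \emph{Uniformisation $p$-adique des courbes de Shimura}, Ast\'erisque \textbf{196--197} (1991).

\bibitem[BFGR06]{BFGR} N. Bruin, E. V. Flynn, J. Gonz\'alez, and V. Rotger, \emph{On finiteness conjectures for endomorphism algebras of abelian surfaces}, Math. Proc. Cambridge Philos. Soc. \textbf{141} (2006).

\bibitem[BP11]{BP} Yu. Bilu and P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. \textbf{173} (2011).

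\bibitem[Buz97]{Buzzard} K. Buzzard, \emph{Integral models of certain Shimura curves}, Duke Math. J. \textbf{87} (1997).

\bibitem[Car86]{Carayol} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. \textbf{59} (1986).

\bibitem[CDPSV21]{CDPSV} J. Cremona, L. Demb\'el\'e, A. Pacetti, C. Schembri, and J. Voight, \emph{On rational Bianchi newforms and abelian surfaces with quaternionic multiplication}, Arithmetic geometry, number theory, and computation, Simons Symposia, Springer, 2021.

\bibitem[Che98]{Chen} I. Chen, \emph{The Jacobians of non-split Cartan modular curves}, Proc. London Math. Soc. \textbf{77} (1998).

\bibitem[CT13]{CT} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. \textbf{162} (2013).

\bibitem[dSE00]{dSE} B. de Smit and B. Edixhoven, \emph{Sur un r\'esultat d'Imin Chen}, Math. Res. Lett. \textbf{7} (2000).

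\bibitem[Ell04]{Ellenberg} J. Ellenberg, \emph{Galois representations attached to $\QQ$-curves and the generalized Fermat equation $A^4+B^2=C^p$}, Amer. J. Math. \textbf{126} (2004).

\bibitem[Flo26]{Florit} E. Florit, \emph{Non-split Cartan curves and a characterization of fake elliptic curves}, arXiv:2608.03934.

\bibitem[GR14]{GR} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. \textbf{89} (2014).

\bibitem[Jor86]{Jordan} B. Jordan, \emph{Points on Shimura curves rational over number fields}, J. Reine Angew. Math. \textbf{371} (1986).

\bibitem[Kat04]{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).

\bibitem[KL90]{KL} V. Kolyvagin and D. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. \textbf{1} (1990).

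\bibitem[KM85]{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Stud. \textbf{108}, Princeton, 1985.

\bibitem[KRY06]{KRY} S. Kudla, M. Rapoport, and T. Yang, \emph{Modular forms and special cycles on Shimura curves}, Ann. of Math. Stud. \textbf{161}, Princeton, 2006.

\bibitem[LF16]{LeFourn} S. Le Fourn, \emph{Surjectivity of Galois representations associated with quadratic $\QQ$-curves}, Math. Ann. \textbf{365} (2016).

\bibitem[LR98]{LR} E. Lapid and J. Rogawski, \emph{On twists of cuspidal representations of $\GL(2)$}, Forum Math. \textbf{10} (1998).

\bibitem[Maz78]{Mazur} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. \textbf{44} (1978).

\bibitem[Mum65]{Mumford} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. \textbf{87} (1965).

\bibitem[Oht74]{Ohta} M. Ohta, \emph{On $\ell$-adic representations of Galois groups obtained from certain two-dimensional abelian varieties}, J. Fac. Sci. Univ. Tokyo \textbf{21} (1974).

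\bibitem[Par18]{Parent} P. Parent, \emph{Heights on squares of modular curves}, Algebra Number Theory \textbf{12} (2018).

\bibitem[RdVP14]{RdV} V. Rotger and C. de Vera-Piquero, \emph{Galois representations over fields of moduli and rational points on Shimura curves}, Canad. J. Math. \textbf{66} (2014).

\bibitem[Sch19]{Schembri} C. Schembri, \emph{Examples of genuine QM abelian surfaces which are modular}, Res. Number Theory \textbf{5} (2019).

\bibitem[Ser68]{Serre68} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[Ser72]{Serre72} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972).

\bibitem[Tay95]{Taylor} R. Taylor, \emph{Representations of Galois groups associated to modular forms}, Proc. ICM (Z\"urich, 1994), Birkh\"auser, 1995.

\bibitem[Thu05]{Thuillier} A. Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}, thesis, Rennes, 2005.

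\bibitem[Voi21]{Voight} J. Voight, \emph{Quaternion algebras}, Grad. Texts in Math. \textbf{288}, Springer, 2021.

\bibitem[Yua24]{Yuan} X. Yuan, \emph{Explicit Kodaira--Spencer map over Shimura curves}, Acta Math. Sinica (Chinese Ser.) \textbf{67} (2024).

\bibitem[Zha93]{Zhang} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. \textbf{112} (1993).

\end{thebibliography}
\end{document}
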